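\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand\mymat[4]{{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}}
\def\Sp{\operatorname{Sp}}
\def\Mp{\operatorname{Mp}}
\def\SL{\operatorname{SL}}
\def\GL{\operatorname{GL}}
\def\SO{\operatorname{SO}}
\def\Or{\operatorname{O}}
\def\Grit{\operatorname{Grit}}
\def\tr{\operatorname{tr}}
\def\IM{\operatorname{Im}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\N{{\mathbb N}}
\def\Q{{\mathbb Q}}
\def\A{{\mathbb A}}
\def\Half{{\mathcal H}}
\def\FF{{\mathcal F}}
\def\Sg{{\mathcal S}}
\def\QQ{{\mathcal Q}}
\def\ee{{\mathfrak e}}
\def\db{\bar\partial}
\def\weak{^{\text{\rm weak}}}
\def\<{\langle}
\def\>{\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{df}[thm]{Definition}

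\begin{document}
\title[Weight two from weight one]
{Weight Two Paramodular Forms from Lifts of Weight One}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a nonlift paramodular newform of weight two and any level~$N$
has a nonzero central $L$-value if and only if it is a sum of products of
two meromorphic Gritsenko lifts of weight one, plus one lift of weight two.
The lifted Jacobi forms are weak of index~$N$ and lie in explicit spaces of
dimension $O(N)$. This constructs the newform of every paramodular abelian
surface of analytic rank zero. The proof uses a residue formula for theta
integrals over the Siegel threefold of level one.
\end{abstract}

\maketitle

\section{Introduction}

This article constructs paramodular cusp forms of weight two. By the
Paramodular Conjecture of Brumer and Kramer \cite{BK}, now known in many
cases \cite{BPPTVY,BCGP}, this is the weight in which abelian surfaces
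over~$\Q$ appear. It is also a difficult weight: it is not cohomological
and no dimension formula is known. Gritsenko lifts are easy to write down,
but abelian surfaces correspond to nonlifts. Apart from the forms induced
from quadratic fields, explicit nonlifts have been found by searching, one
level at a time. Poor and Yuen \cite{PY} wrote the nonlift of level~$277$
as a rational function of lifts, and Gritsenko, Poor and Yuen
\cite{GPY,GPY2} made nonlift Borcherds products from theta blocks.

We give one construction that works at all levels, and we determine exactly
which nonlift eigenforms it produces. There are no holomorphic Jacobi forms
of weight one and trivial character, but there are many weak ones. Their
Gritsenko lifts are meromorphic paramodular forms of weight one with simple
poles on Humbert surfaces. In a sum of products of such lifts the poles can
cancel. The full result, which includes oldforms, is Theorem~\ref{main}.
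For newforms it reads as follows. We normalize the spinor $L$-function to
have its center at $s=\frac12$.

\begin{thm}\label{intro}
Let $N\in\N$ and let $F\in S_2(K(N))$ be a nonlift newform. We have
$L(\frac12,F)\ne0$ if and only if there are weak Jacobi forms
$\phi_i,\phi_i'\in J_{1,N}\weak$ and $\psi\in J_{2,N}\weak$ such that
\begin{equation}\label{quad}
F=\Grit(\psi)+\sum_i\Grit(\phi_i)\Grit(\phi_i').
\end{equation}
In this case the $\phi_i$ and $\phi_i'$ may be chosen with Fourier support
in $r^2-4Nn\le 2N$, and $\psi$ with support in $r^2-4Nn\le4N$.
If $L(\frac12,F)=0$, then $F$ is orthogonal to every holomorphic form of
the shape~\eqref{quad}.
\end{thm}

The closest earlier result is the theorem of Borisov and Gunnells \cite{BG}
on elliptic modular forms: modulo Eisenstein series, the products of two of
their weight one Eisenstein series span the same space as the weight two
eigenforms of analytic rank zero. Their proof uses modular symbols, which
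are not available for our forms. Products of two holomorphic lifts in
degree two were considered by Raum \cite{Raum}, who conjectured that they
span the even weight Siegel modular forms of level one and checked this up
to weight~$172$.

The proof starts from a theta lift of~$F$ to a $\db$-closed $(0,1)$-form of
weight~$\frac32$ on $\Sp_2(\Z)\backslash\Half_2$. The central value enters
through Yamana's nonvanishing theorem \cite{Yam}. We solve the
$\db$-equation with a simple pole on the locus of products of elliptic
curves, and compute the lift back to $K(N)$ by Stokes' theorem. The residue
gives the products in~\eqref{quad} and the boundary gives $\Grit(\psi)$.

Several of these ideas have precedents. Our theta kernel is a Dolbeault
relative of the forms of Kudla and Millson \cite{KM}. Coherent cohomology
classes of Siegel threefolds are pushed forward from products of modular
curves in \cite{LPSZ}. Preimages with meromorphic singularities under
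lowering operators appear in \cite{WR}, and degree two theta integrals with
a pole on the diagonal appear in \cite{BCP}. We use Arthur's classification
through the results of Schmidt \cite{Sch1,Sch2}.

\section{Examples of quadratic expressions in lifts}

The notation in this section is explained in \S\ref{liftings}. The
Fourier Jacobi coefficient of index $mN$ of the right side of~\eqref{quad} is
$$
\psi|V_m+\sum_i\ \sum_{a=0}^m(\phi_i|V_a)(\phi_i'|V_{m-a}).
$$
All the ingredients are explicit. By \cite[\S9]{EZ}, weak Jacobi forms are
polynomials in $E_4$, $E_6$, $\phi_{0,1}$ and the two theta blocks
$\phi_{-2,1}=\vartheta(\tau,z)^2/\eta^6$ and
$\phi_{-1,2}=\vartheta(\tau,2z)/\eta^3$. The support conditions of
Theorem~\ref{intro} say that $\eta^{12}\phi_i$, $\eta^{12}\phi_i'$ and
$\eta^{24}\psi$ are holomorphic Jacobi forms, so they define spaces of
dimension $O(N)$.
\smallskip

{\bf N=3.} This level shows how the poles cancel and why $\psi$ is needed. Set
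\begin{align*}
\phi&=E_4\phi_{-2,1}\phi_{-1,2}
 =\zeta^2-2\zeta+2\zeta^{-1}-\zeta^{-2}+O(q),\\
\psi&=\tfrac1{24}E_4\phi_{-2,1}(\phi_{0,1}^2-E_4\phi_{-2,1}^2)
 =\zeta^2+2\zeta-6+2\zeta^{-1}+\zeta^{-2}+O(q).
\end{align*}
We claim that $\Grit(\phi)^2=\Grit(\psi)$. The poles lie on the Humbert
surfaces of discriminants~$1$ and~$4$. Both are mirrors $\lambda^\perp$ of
reflections acting by~$-1$ on the discriminant group, so $\Grit(\phi)$ is
odd across them. Hence on each mirror both sides have a polar part
$c\,(\lambda,Z)^{-2}$ with $c$ constant. These constants can be read off at
$z=0$ and $z=\frac12$ from the Fourier Jacobi coefficients of index zero,
which agree by the classical identity
$$
\left(\tfrac{\vartheta'}{\vartheta}(\tau,2z)
-2\tfrac{\vartheta'}{\vartheta}(\tau,z)\right)^2=\wp(\tau,2z)+2\wp(\tau,z).
$$
The difference of the two sides therefore lies in $M_2(K(3))=\{0\}$.
\smallskip

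{\bf N=277.} The nonlift newform of this level belongs to an abelian surface
\cite{BPPTVY} of analytic rank zero \cite[277.a]{LMFDB}. So it has an
expression~\eqref{quad} with poles only on Humbert surfaces of discriminant
at most~$554$. We have not computed this expression.
\smallskip

{\bf N=587.} The nonlift Borcherds product of \cite{GPY2} is antisymmetric.
Its central value vanishes, and it has no expression~\eqref{quad}.

\section{Paramodular forms, Jacobi forms and liftings}\label{liftings}

Write $e(x)=e^{2\pi ix}$. Let $\Half_n$ be the Siegel upper half space,
$\Sp_n$ the symplectic group of degree~$n$ and $\Mp_n$ its metaplectic
cover. For the paramodular group $K(N)$, its Fricke involution $\mu_N$, the
odd theta function~$\vartheta$ and spaces of Jacobi forms we follow
\cite{GPY}. A form of weight~$k$ is {\it symmetric\/} if $\mu_N$ acts on it
by $(-1)^k$.

Let $\Lambda=U\oplus U\oplus\<2N\>$, where $U$ is the hyperbolic plane. Set
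$Q(x)=\frac12(x,x)$, $V=\Lambda\otimes\Q$ and $A=\Lambda'/\Lambda$. The
signature is $(3,2)$. We identify $\Half_2$ with the lines in one component
of the cone
$$
\{Z\in V\otimes\C:\ (Z,Z)=0,\ (Z,\bar Z)<0\}.
$$
Let $\Gamma$ be the group of isometries of $\Lambda$ that preserve this
component and act trivially on~$A$. The symmetric paramodular forms of
weight~$k$ are the $\Gamma$-invariant holomorphic functions on the component
that are homogeneous of degree~$-k$, see \cite{GH,GN}. When we evaluate a
form we normalize $(Z,\bar Z)=-1$. The Petersson product is then
$\<H,F\>=\int_{\Gamma\backslash\Half_2}H\bar F$. For
$\lambda\in V\otimes\R$ set
$$
s_\lambda=(\lambda,\bar Z),\qquad M(\lambda)=Q(\lambda)+2|s_\lambda|^2.
$$
The form $M$ is positive definite; it is the majorant of $Q$ at~$Z$. For
primitive $\lambda\in\Lambda'$ with $Q(\lambda)>0$, the divisor
$\lambda^\perp$ is a Humbert surface of discriminant $4NQ(\lambda)$.

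Let $\rho_n$ be the Weil representation of $\Mp_n(\Z)$ on $\C[A^n]$, with
basis $\ee_\mu$. A product of forms of types $\bar\rho_n$ and $\rho_n$
always means their contraction. The theta decomposition \cite[\S5]{EZ}
identifies a weakly holomorphic Jacobi form
$\phi=\sum c(n,r)q^n\zeta^r$ of weight~$k$ and index~$N$ with a weakly
holomorphic form~$g$ of weight $k-\frac12$ and type $\bar\rho_1$, with
components $g_r=\sum_nc(n,r)q^{n-r^2/4N}$. For $\lambda\in\Lambda'$ let
$c_g(\lambda)$ be the coefficient of $q^{-Q(\lambda)}$ in $g_\lambda$.

Let $\FF$ be the standard fundamental domain of $\SL_2(\Z)$ and
$\FF_R=\FF\cap\{y\le R\}$. For $k\in\{1,2\}$ and $R\ge1$ define
\begin{align*}
\theta_k(\tau,Z)&=\sum_{\lambda\in\Lambda'}
 s_\lambda^k\,q^{Q(\lambda)}e^{-4\pi y|s_\lambda|^2}\ee_\lambda,\\
\Phi_k^R(g)&=\int_{\FF_R}g\,\theta_k\,y^{k-1}dx\,dy,\qquad
\Phi_k(g)=\lim_{R\to\infty}\Phi_k^R(g).
\end{align*}
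Integration over $x$ gives
\begin{equation}\label{tail}
T_k^R(g):=\Phi_k(g)-\Phi_k^R(g)=\sum_{\lambda\ne0}c_g(\lambda)s_\lambda^k
\int_R^\infty e^{-4\pi y|s_\lambda|^2}y^{k-1}dy .
\end{equation}
So the limit exists away from the divisors $\lambda^\perp$ with
$c_g(\lambda)\ne0$. Along such a divisor the singular part is a constant
multiple of $(\lambda,Z)^{-k}$.

Now let $\phi$ be weak. For $m\ge1$ let $V_m$ be the usual index raising
operator,
$$
c(n,r;\phi|V_m)=\sum_{d|(n,r,m)}d^{k-1}c(nm/d^2,r/d),
$$
and set
$$
\phi|V_0=\begin{cases}
-\frac1{2\pi i}\sum_{r>0}c(0,r)\frac{\vartheta'}{\vartheta}(\tau,rz)
 &\text{if }k=1,\\[2pt]
\frac1{(2\pi i)^2}\sum_{r>0}c(0,r)\,\wp(\tau,rz)&\text{if }k=2.
\end{cases}
$$
Borcherds extended Gritsenko's lift \cite{Gr} to inputs with poles. The
next statement is his theorem for the lattice~$\Lambda$, with the Fourier
expansion grouped by powers of $e(\omega)$.

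\begin{thm}\label{lift}{\rm(\cite[Theorem 14.3]{Bor})}
Let $k\in\{1,2\}$ and let $\phi\in J_{k,N}\weak$ correspond to~$g$. Then
$\Phi_k(g)$ is a meromorphic symmetric paramodular form of weight~$k$ and
level~$N$. Up to a nonzero factor independent of~$\phi$, it equals
$$
\Grit(\phi)\mymat\tau zz\omega
=\sum_{m\ge0}(\phi|V_m)(\tau,z)\,e(mN\omega)
$$
for large $\IM\omega$. In a fixed Weyl chamber, the Fourier expansion
converges absolutely for large imaginary part.
\end{thm}

\begin{df}
Let $\QQ_N\subseteq M_2(K(N))$ be the space of holomorphic forms of the
shape~\eqref{quad}, with $\phi_i,\phi_i'\in J_{1,N}\weak$ and
$\psi\in J_{2,N}\weak$.
\end{df}

By an {\it eigenform\/} we mean a nonzero $F\in S_2(K(N))$ that is an
eigenvector of the Hecke operators at all $p\nmid N$ and of the
Atkin--Lehner involutions at all $p|N$. We call the latter eigenvalues
$\epsilon_p(F)$, and set $\epsilon_p(F)=1$ for $p\nmid N$. An eigenform is
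of {\it general type\/} if its Satake parameters are those of a cuspidal
representation of $\GL(4)$. We use the following facts.
\begin{itemize}
\item Nonlift newforms are of general type \cite{Sch1,Sch2}.
\item The cusp forms that share almost all Hecke eigenvalues with an
eigenform of general type lie in one irreducible cuspidal representation
$\pi$ of $\operatorname{PGSp}(4)\cong\SO(V)$, and every $\pi_p$ is generic
\cite{Sch1}.
\item For a newform of general type, $\epsilon_p(F)$ is the local root number
$\varepsilon(\frac12,\pi_p)$ \cite[\S7.5]{RS}.
\end{itemize}
The local $L$-factors of such a~$\pi$ are finite and nonzero at $s=\frac12$,
so it does not matter whether $L(s,F)=L(s,\pi)$ is completed. In weight two
the archimedean root number is~$1$.

\section{A residue formula}

We use a second copy of $\Half_2$, with variable
$$
W=\mymat{\tau_1}ww{\tau_2}=X+iY,\qquad \tau_j=x_j+iy_j,\qquad w=x_0+iy_0,
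$$
and we write $dW=d\tau_1\wedge dw\wedge d\tau_2$. For
$\lambda=(\lambda_1,\lambda_2)\in(\Lambda')^2$ let $Q(\lambda)$ be the
matrix with entries $\frac12(\lambda_i,\lambda_j)$, and let $s$ be the
column with entries $s_j=s_{\lambda_j}$. Define
\begin{gather*}
E_\lambda=e(\tr Q(\lambda)W)\,e^{-4\pi s^*Ys},\\
\nu_1=s_1d\bar\tau_1+s_2d\bar w,\qquad \nu_2=s_1d\bar w+s_2d\bar\tau_2,\\
\Theta(W,Z)=\sum_{\lambda\in(\Lambda')^2}E_\lambda\,\nu_1\wedge\nu_2\ \ee_\lambda .
\end{gather*}
In $Z$ this series is $\Gamma$-invariant of weight two. In $W$ it is a
$(0,2)$-form.

\begin{lm}\label{kernel}
The form $\Theta$ is $\db$-closed and has weight~$\frac32$ and
type~$\rho_2$. Its pullback to $w=0$ is
$\theta_1(\tau_1)\otimes\theta_1(\tau_2)\,d\bar\tau_1\wedge d\bar\tau_2$.
Its terms with $\lambda_2=0$ add up to
$\theta_2(\tau_1)\otimes\ee_0\,d\bar\tau_1\wedge d\bar w$.
\end{lm}

\begin{proof}
We have $\db E_\lambda=-2\pi iE_\lambda(\bar s_1\nu_1+\bar s_2\nu_2)$, so each
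term is closed. The entries of $ss^t$ depend only on the projection of
$\lambda$ to the negative plane of~$Z$, and they are pluriharmonic because
$\bar Z$ is isotropic. Let $J=CW+D$. The transformation law of theta series
with pluriharmonic coefficients \cite{KV} says that
$\sum_\lambda ss^tE_\lambda\ee_\lambda$ has type $\rho_2$ and factor of
automorphy $S\mapsto(\det J)^{3/2}(\det\bar J)\,\bar JS\bar J^t$. The matrix
of differentials of $\bar W$ transforms by
$S\mapsto\bar J^{-t}S\bar J^{-1}$. Hence the column $(\nu_1,\nu_2)$ is in
effect multiplied by $\bar J^{-t}$, and $\nu_1\wedge\nu_2$ cancels the
factor $\det\bar J$. The last two statements are immediate.
\end{proof}

A form on $\Half_2$ is {\it rapidly decreasing\/} if its coefficients are
$O(y_2^{-n})$ on every Siegel set for every~$n$. The following theorem is
the main tool of this article.

\begin{thm}\label{residue}{\rm(Residue formula)}
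Let $\alpha$ be a smooth, rapidly decreasing, $\db$-closed $(0,1)$-form of
weight~$\frac32$ and type~$\bar\rho_2$. Then
$$
I(\alpha)=\int_{\Sp_2(\Z)\backslash\Half_2}\alpha\wedge\Theta\wedge dW
$$
lies in $\QQ_N$. It has an expression~\eqref{quad} that satisfies the
support conditions of Theorem~\ref{intro}.
\end{thm}

We first describe a neighborhood of infinity. Set $a=y_0/y_1$ and
$t=\det Y/y_1=y_2-a^2y_1$, and let
$$
\Sg=\{W:\ \tau_1\in\FF,\ |a|\le\tfrac12,\ y_2\ge y_1,\ 0\le x_0,x_2\le1\}.
$$
On $\Sg$ we have $\frac34y_2\le t\le y_2$. The function
$h(W)=\max_\gamma t(\gamma W)$, for $\gamma\in\Sp_2(\Z)$, is the reciprocal
of the minimum of the period lattice of~$W$. It is locally Lipschitz and is
proper on the quotient. By reduction theory, for large~$R$ the set
$\Sg\cap\{t>R\}$ covers $\{h>R\}$ twice, up to a null set, and $h=t$ on it.

Let $\Psi_5$ be Igusa's cusp form of weight~$5$, which has a character of
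order two. It vanishes simply on the union $D$ of the translates of
$\{w=0\}$ and nowhere else, and
$\Psi_5=2\pi i\,w\,\eta(\tau_1)^{12}\eta(\tau_2)^{12}+O(w^3)$. Set
$\delta(w)=1+|\sin\pi w|^{-1}$, a locally integrable function.

\begin{lm}\label{primitive}
There is a smooth $u:\Half_2\to\C[A^2]$, of polynomial growth on Siegel
sets, such that $v=u/\Psi_5$ has weight $\frac32$ and type $\bar\rho_2$, and
$\db u=\Psi_5\alpha$. There are constants $C$ and $y^*$ such that
\begin{equation}\label{vbound}
|v|\ll y_2^C\,\delta(w)\,e^{\pi(y_1+y_2)}
\qquad\text{on }\Sg\cap\{y_2\ge y^*\}.
\end{equation}
\end{lm}

\begin{proof}
Pass to a torsion free normal subgroup of finite index. The quotient of
$\Half_2$ is a complete K\"ahler manifold. On it $\Psi_5\alpha\wedge dW$ is
a closed, square integrable $(3,1)$-form with values in the tensor product
of a flat unitary bundle and the line bundle of weight
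$5+\frac32-3=\frac72$. The curvature is a positive constant times the
K\"ahler form. By the $L^2$ existence theorem \cite[Th\'eor\`eme 4.1]{Dem},
the equation $\db u=\Psi_5\alpha$ has a square integrable solution, which is
smooth. Average it over the finite quotient group. In invariant norms,
$|u(W)|$ is bounded by a constant times
$\|u\|_{L^2(B)}+\sup_B|\db u|$, where $B$ is the unit ball about~$W$. On a
Siegel set, $B$ maps to the quotient with multiplicity at most polynomial
in~$y_2$. So $u$ has polynomial growth.

By \cite{GN}, with $c(n,r)$ the coefficients of $\phi_{0,1}$,
$$
\Psi_5=\eta(\tau_1)^9\vartheta(\tau_1,w)\,e(\tfrac12\tau_2)
\prod_{m\ge1,\ n\ge0,\ r\in\Z}\bigl(1-e(n\tau_1+rw+m\tau_2)\bigr)^{c(nm,r)}.
$$
The exponents vanish unless $r^2\le4nm+1$, which forces $|r|\le n+m$. On
$\Sg$ this gives $ny_1+ry_0+my_2\ge\frac12(ny_1+my_2)$. The exponents are
$O(e^{C\sqrt{nm}})$, so the product tends to~$1$ uniformly on $\Sg$ as
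$y_2\to\infty$. The triple product for $\vartheta$ now gives
$|\Psi_5|\gg|\sin\pi w|\,e^{-\pi(y_1+y_2)}$ for large~$y_2$.
\end{proof}

The function $v$ supplies the Jacobi forms. For $\lambda\in(\Lambda')^2$ set
$$
v^\lambda(\tau_1,w,y_2)=\int_0^1v_\lambda\,e(Q(\lambda_2)\tau_2)\,dx_2 .
$$
Since $\db v=\alpha$ away from~$D$, for every $n$ we have
\begin{equation}\label{ode}
\partial v^\lambda/\partial y_2=O\bigl(y_2^{-n}e^{-2\pi Q(\lambda_2)y_2}\bigr)
\qquad\text{on }\Sg\cap\{y_2\ge y^*\},\ w\notin\Z.
\end{equation}

\begin{lm}\label{inputs}
\begin{itemize}
\item[(1)] We have $(wv)|_{w=0}=\sum_ig_i(\tau_1)\otimes g_i'(\tau_2)$,
where the $g_i$ and $g_i'$ are weakly holomorphic of weight~$\frac12$ and
type~$\bar\rho_1$, with $q$-order at least~$-\frac12$.
\item[(2)] The limits
$g_\mu=\lim_{y_2\to\infty}v^{(\mu,0)}$, for $\mu\in A$, do not depend
on~$w$. They are the components of a weakly holomorphic form $g$ of
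weight~$\frac32$ and type~$\bar\rho_1$, with $q$-order at least~$-1$.
\end{itemize}
\end{lm}

\begin{proof}
(1) The restriction $u|_{w=0}$ is holomorphic because $\db u$ vanishes
on~$D$. It has polynomial growth, and it equals
$2\pi i\,\eta(\tau_1)^{12}\eta(\tau_2)^{12}$ times $(wv)|_{w=0}$. The
coordinate $w$ has weight~$-1$ in each $\tau_j$, and $\rho_2$ restricts to
$\rho_1\otimes\rho_1$. So in each variable $(wv)|_{w=0}$ lies in the finite
dimensional space described, and therefore it lies in its tensor square.

(2) By \eqref{ode} the limit exists, and
\begin{equation}\label{limit}
v^{(\mu,0)}-g_\mu=O(y_2^{-n})\qquad\text{on }\Sg\cap\{y_2\ge y^*\}.
\end{equation}
The Jacobi group carries this to all $(\tau_1,w)$. The limit is holomorphic
for $w\notin\Z\tau_1+\Z$ because $\alpha\to0$, and it has at most simple
poles by \eqref{vbound} and~\eqref{limit}. The Heisenberg group fixes the
vectors $\ee_{(\mu,0)}$, so $g_\mu$ is an elliptic function of~$w$. An
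elliptic function with at most one simple pole is constant. The first copy
of $\Mp_1(\Z)$ gives the transformation law. Taking
$y_2=\max(y_1,y^*)$ and $w=\frac12$ gives $|g|\ll y_1^Ce^{2\pi y_1}$.
\end{proof}

Fix a smooth function $\chi$ that equals~$1$ on $[0,1]$ and $0$ on
$[2,\infty)$. The boundary term in Stokes' theorem is
$$
B_R=\int_\Sg\db\chi(t/R)\wedge v\,\Theta\wedge dW .
$$
The function $v$ may grow faster than $\Theta$ decays, so we have to use
cancellation in the real directions.

\begin{lm}\label{boundary}
Suppose that $s_\lambda\ne0$ for all nonzero $\lambda\in\Lambda'$. Then
$B_R\to c\,\Phi_2(g)$ as $R\to\infty$, with an absolute constant~$c$.
\end{lm}

\begin{proof}
The terms with $\lambda_2=0$ contain $d\bar\tau_1\wedge d\bar w$, so they
meet only the $d\bar\tau_2$ part of $\db\chi(t/R)$. By~\eqref{limit} we may
replace $v^{(\mu,0)}$ by $g_\mu$ with an error $o(1)$. We have
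$dy_0\,dy_2=y_1\,da\,dt$, and $y_2\ge y_1$ means $y_1\le t/(1-a^2)$. By
Lemma~\ref{kernel} these terms give a constant times
$$
\int_R^{2R}\frac{\chi'(t/R)}{R}\int_{-1/2}^{1/2}\Phi_2^{t/(1-a^2)}(g)\,da\,dt
+o(1),
$$
which tends to $-\Phi_2(g)$.

We show that the terms with $\lambda_2\ne0$ contribute $o(1)$. The
coefficient of $\db\chi(t/R)\wedge\nu_1\wedge\nu_2$ is independent of~$X$
and is $O(|s|^2)$. The region $R\le t\le2R$ has volume $O(R^3)$. So it is
enough to save a factor exponential in~$t$. We use
$$
|E_\lambda|=\exp\bigl(-2\pi y_1M(\lambda_1+a\lambda_2)-2\pi tM(\lambda_2)\bigr).
$$

{\it Step 1.} The terms with $M(\lambda_2)\ge2$ are handled
by~\eqref{vbound}, because
$\pi(y_1+y_2)\le\frac83\pi t\le\frac43\pi tM(\lambda_2)$.

{\it Step 2.} Finitely many $\lambda_2\ne0$ remain. Choose $c_0>0$ with
$$
M(\lambda_2)-\max(Q(\lambda_2),0)=\min\bigl(M(\lambda_2),2|s_2|^2\bigr)\ge2c_0
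$$
for all of them. Integrate \eqref{ode} from $\max(y_1,y^*)$ to $y_2$, an
interval of length at most~$t$, and use~\eqref{vbound} at its left end.
This gives
$$
|v^\lambda|\,e^{2\pi Q(\lambda_2)y_2}
\ll t^C\delta(w)\,e^{2\pi y_1}e^{2\pi t\max(Q(\lambda_2),0)},
$$
and hence, uniformly in $\lambda_1$,
$$
\Bigl|\int_0^1v_\lambda E_\lambda\,dx_2\Bigr|
\ll t^C\delta(w)\exp\bigl(2\pi y_1(1-M(\lambda_1+a\lambda_2))-4\pi c_0t\bigr).
$$
This handles the region $y_1\le c_0t$. In the rest of $\Sg$ it handles the
$\lambda_1$ with $M(\lambda_1+a\lambda_2)\ge2$ for all $|a|\le\frac12$.

{\it Step 3.} There remain finitely many $\lambda$ and the region
$y_1>c_0t$. For large $R$, all three entries of $X$ run over full periods
there. For $y_0\ne0$ set
$$
f(Y)=\int v_\lambda\,e(\tr Q(\lambda)W)\,dX .
$$
Let $\kappa_0=\max(c_0^{-1},y^*)/t$. For $\kappa_0\le\kappa\le1$ the torus
over $\kappa Y$ misses~$D$, and $\db v=\alpha$ gives
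$\frac d{d\kappa}f(\kappa Y)=O(t\,e^{-2\pi\kappa\tr Q(\lambda)Y})$. The
matrix $\kappa_0Y$ is bounded, so \eqref{vbound} gives
$f(\kappa_0Y)\ll\ell$, where $\ell=\log(2+t/|y_0|)$. Thus
$f(Y)\ll t\ell\max(1,e^{-2\pi\tr Q(\lambda)Y})$. Since
$s^*Ys\ge t|s_2|^2$, we get
$$
\Bigl|\int v_\lambda E_\lambda\,dX\Bigr|
\ll t\ell\max\bigl(e^{-4\pi t|s_2|^2},e^{-2\pi tM(\lambda_2)}\bigr)
\le t\ell\,e^{-4\pi c_0t}.
$$
As $\ell$ is integrable in $y_0$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{residue}]
Take $Z$ as in Lemma~\ref{boundary}. Apply Stokes' theorem to the compactly
supported $(3,2)$-form $\chi(h/R)\,v\,\Theta\wedge dW$ on the quotient.
This form has a simple pole on~$D$. By Lemmas~\ref{kernel}
and~\ref{inputs}, there are absolute constants $c_1$ and $c_2$ with
\begin{multline*}
\int\chi(h/R)\,\alpha\wedge\Theta\wedge dW=c_1B_R\\
+c_2\sum_i\int_{\FF\times\FF}\chi\Bigl(\frac{\max(y_1,y_2)}R\Bigr)
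(g_i\theta_1)(\tau_1)\,(g_i'\theta_1)(\tau_2)\,dx_1dy_1dx_2dy_2 .
\end{multline*}
The last integral is the average of $\Phi_1^t(g_i)\Phi_1^t(g_i')$ against
the measure $-d\chi(t/R)$. Letting $R\to\infty$, we obtain
$$
I(\alpha)=c_1c\,\Phi_2(g)+c_2\sum_i\Phi_1(g_i)\Phi_1(g_i')
$$
for a dense set of~$Z$. The left side is continuous in~$Z$.

The bounds on the $q$-orders in Lemma~\ref{inputs} are the asserted support
conditions. They show that $g_i$ and $g_i'$ come from weak Jacobi forms.
The same holds for $g$ once we know that $c(-1,0)=0$. Take $\lambda\in U$
with $Q(\lambda)=1$; it is primitive in $\Lambda'$. No $\Phi_1(g_i)$ or
$\Phi_1(g_i')$ has a pole along $\lambda^\perp$, and by~\eqref{tail} the
pole of $\Phi_2(g)$ there is a nonzero multiple of $c(-1,0)$. Since
$c_1c\ne0$, this coefficient vanishes. By Theorem~\ref{lift} the right side
is now a meromorphic form of the shape~\eqref{quad}. It is locally bounded,
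so it is holomorphic.
\end{proof}

\section{Theta lifts to the metaplectic group}

For a symmetric $F\in S_2(K(N))$ define
$$
\beta_F(W)=\<\Theta(W,\cdot),F\>,
$$
a $(0,2)$-form of weight $\frac32$ and type $\rho_2$. Known results decide
whether some theta lift of $F$ is nonzero. We need this particular lift to
be nonzero, because it is what keeps the level equal to~$N$. The next two
lemmas play the role of Howe's lattice model \cite[Chapter~5]{MVW} for an
arbitrary~$\Lambda$, including at~$p=2$. Let $K_p$ be the group of
isometries of $\Lambda_p$ acting trivially on $\Lambda_p'/\Lambda_p$, and
let $K=\prod_pK_p$. A pair of vectors is {\it primitive\/} if it is a basis
of a direct summand.

\begin{lm}\label{witt}
Two primitive pairs in $\Lambda_p'$ with the same matrix $Q$ and the same
classes modulo $\Lambda_p$ lie in one $K_p$-orbit.
\end{lm}

\begin{proof}
Glue $\Lambda_p$ and $P=\Lambda_p(-1)$ to an even unimodular lattice
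$\widetilde\Lambda$, so that $\widetilde\Lambda/P=\Lambda_p'$. Let
$\lambda$ and $\lambda^*$ be the two pairs. There are $b_1,b_2\in P'$ such
that $\lambda_j+b_j$ and $\lambda_j^*+b_j$ lie in $\widetilde\Lambda$.
Adjoining either lifted pair to $P$ gives a direct summand of
$\widetilde\Lambda$. The identity on $P$, together with
$\lambda_j+b_j\mapsto\lambda_j^*+b_j$, is an isometry between these
summands. By Witt's theorem over local rings \cite{Kn}, an isometry between
direct summands of a nonsingular quadratic module extends to the module.
The extension fixes $P$ pointwise. So it preserves $\Lambda_p$, acts
trivially on $\Lambda_p'/\Lambda_p$, and sends $\lambda$ to~$\lambda^*$.
\end{proof}

For $\mu\in A^2$ let $\varphi_\mu$ be the characteristic function of
$\mu+\widehat\Lambda^2\subseteq V(\A_f)^2$. For a rational symmetric matrix
$T$ let $X_T=\{\lambda\in V(\A_f)^2:Q(\lambda)=T\}$.

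\begin{lm}\label{lattice}
Let $\det T\ne0$. Every $K$-invariant Schwartz function on $V(\A_f)^2$
agrees on $X_T$ with a linear combination of the functions
$\lambda\mapsto\varphi_\mu(\lambda b)$, for $\mu\in A^2$ and
$b\in\GL_2(\Q)$.
\end{lm}

\begin{proof}
For each $\lambda\in X_T$ there is a $b\in\GL_2(\Q)$ such that $\lambda b$
is primitive in every $\Lambda_p'$. The number
$d(\lambda)=(4N)^2|\det Q(\lambda b)|$ is a positive integer independent
of~$b$. By Lemma~\ref{witt} the $K$-orbits in $X_T$ are open, so a compact
$K$-stable subset is a finite union of orbits. It therefore suffices to
treat the characteristic function of one orbit $K\lambda$. We do this for
all $T$ at once, by induction on $d(\lambda)$. Translating by~$b$, we may
assume that $\lambda$ is primitive, of class~$\mu$. By Lemma~\ref{witt},
the support of $\varphi_\mu$ in $X_T$ consists of $K\lambda$ and finitely
many orbits of imprimitive pairs. Those orbits have smaller~$d$.
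\end{proof}

\begin{prop}\label{nonzero}
Let $F$ be a symmetric eigenform of general type. Then
$\<\theta_2(\tau,\cdot),F\>=0$, and $\beta_F$ is rapidly decreasing. We have
$\beta_F\ne0$ if and only if
\begin{equation}\label{star}
L(\tfrac12,F)\ne0\quad\text{and}\quad
\epsilon_p(F)=\varepsilon(\tfrac12,\pi_p)\ \text{ for all }p|N.
\end{equation}
\end{prop}

\begin{proof}
Let $G=\Or(V)=\SO(V)\times\{\pm1\}$, and let $G(\R)^+$ be the stabilizer of
our component of the cone. Strong approximation gives
$G(\A)=G(\Q)G(\R)^+K$. Fix a base point $Z_0$ and define
$f(\gamma g_\infty k)=F(g_\infty Z_0)$. The Atkin--Lehner element at~$p$
acts by $-1$ on $\Lambda_p'/\Lambda_p$, so $-1\in G(\Q_p)$ acts on $f$ by
$\epsilon_p(F)$. Thus $f$ generates an irreducible cuspidal representation
$\sigma$ of $G(\A)$ extending~$\pi$. At the real place, $f$ is fixed by
$\Or(3)$ and has weight~$2$ for $\Or(2)$.

The theta lifts of $\sigma$ to degrees $0$ and $1$ vanish. Otherwise
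$p^{1/2}$ would be a Satake parameter for almost all~$p$, which is
impossible for a unitary cuspidal representation of $\GL(4)$ \cite{JS}.
This gives $\<\theta_2,F\>=0$. By the tower property \cite{Ral}, the lift
of $\sigma$ to $\Mp_2$ is cuspidal. The coefficients of $\beta_F$ come from
the lifts of $f$ with Schwartz functions $\varphi_{ij}\otimes\varphi_\mu$,
where $\varphi_{ij}$ is $s_is_j$ times the Gaussian at~$Z_0$. So $\beta_F$
is rapidly decreasing.

Yamana's theorem \cite{Yam}, see also \cite[\S1]{GQT}, says here that the
lift of $\sigma$ to $\Mp_2$ is nonzero if and only if
$L(\frac12,\pi)\ne0$ and all local lifts are nonzero. At each place exactly
one of the two extensions of $\pi_v$ to $G$ has a nonzero local lift
\cite{GS,AB}. At~$p$, since $V$ is split, it is the extension on which $-1$
acts by $\varepsilon(\frac12,\pi_p)$ \cite[Theorem~1.4]{GS}. At the real
place it is $\sigma_\infty$. Indeed, $\sigma_\infty\otimes\det$ contains the
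determinant of $\Or(3)$, which does not occur in functions on two copies of
$\R^3$. So the lift of $\sigma$ is nonzero exactly when \eqref{star} holds.
It remains to show that $\beta_F\ne0$ in that case.

Project the lift to an irreducible summand~$\sigma'$. This gives a
surjection from the Weil representation onto $\sigma\otimes\sigma'$. By
Howe's theorem \cite{Howe}, the corresponding map at the real place is
unique up to a scalar, and is injective on the joint harmonics of every
compact type of least degree in $\sigma_\infty$. So our surjection is the
tensor product of this map and a surjection at the finite places. Every
compact type of $\sigma_\infty$ has $\Or(2)$-weight at least~$2$, and hence
degree at least~$2$. The type of $f$ has degree~$2$, and its joint
harmonics with the same $\SO(2)$-weight as $f$ are spanned by the
$\varphi_{ij}$. Therefore the lift of $f$ with
$\varphi_{ij}\otimes\varphi$ is nonzero for some $i,j$ and some
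finite Schwartz function~$\varphi$.

A nonzero cusp form has a nonzero Fourier coefficient with $\det T\ne0$,
compare \cite{Li}. For otherwise its constant term in $x_2$ would be
invariant under translations of~$w$. By $\SL_2(\Q)$-invariance it would be
invariant under the whole Heisenberg group, and so would vanish by
cuspidality. All coefficients of index $\mymat m000$ would then vanish, and
hence all singular ones.

Replacing $\varphi$ by a translate under $\Mp_2(\A_f)$, we may assume that
such a coefficient is nonzero on $\Mp_2(\R)$. We may also average $\varphi$
over~$K$. The coefficient depends only on the restriction of $\varphi$
to~$X_T$. By Lemma~\ref{lattice} we may take
$\varphi(\lambda)=\varphi_\mu(\lambda b)$, and by automorphy under
$\GL_2(\Q)$ we may take $b=1$. Thus $\beta_F\ne0$.
\end{proof}

\begin{lm}\label{harmonic}
Let $F$ be a symmetric eigenform of general type. Then
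$F^\sharp(Z)=\<\Theta(\cdot,Z),\beta_F\>$ equals $I(\alpha)$ for an $\alpha$
as in Theorem~\ref{residue}. It is a cusp form, with the Hecke eigenvalues
of $F$ at all $p\nmid2N$. For every symmetric cusp form $F'$ of weight two,
\begin{equation}\label{adjoint}
\<F^\sharp,F'\>=\<\beta_{F'},\beta_F\>.
\end{equation}
\end{lm}

\begin{proof}
Here the inner product of $(0,2)$-forms is the $L^2$ product on
$\Sp_2(\Z)\backslash\Half_2$. Define $\alpha$ by the conjugate linear Hodge
star, so that $\int\alpha\wedge\beta\wedge dW=\<\beta,\beta_F\>$ for
all~$\beta$. Then $\alpha$ is a rapidly decreasing $(0,1)$-form of weight
$3-\frac32$ and type~$\bar\rho_2$, and $F^\sharp=I(\alpha)$. Fubini's
theorem gives~\eqref{adjoint}.

We check that $\db\alpha=0$. A holomorphic form of weight $k$ on $\Half_2$
has infinitesimal character $(k-1,k-2)$. For $F$ this is $(1,0)$, which
becomes $(\frac12,\frac12)$ in the coordinates of $\mathfrak{so}(5)$. The
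theta correspondence for $(\Or(V),\Mp_2)$ preserves these coordinates
\cite{Prz}. So $\beta_F$ has infinitesimal character $(\frac12,\frac12)$.
This is Weyl conjugate to $(\frac12,-\frac12)$, the infinitesimal character
of a holomorphic form of weight~$\frac32$. On $(0,q)$-forms of a given
weight, the $\db$-Laplacian is a multiple of the Casimir operator minus its
eigenvalue on holomorphic forms of that weight \cite{OO}. So $\beta_F$ is
harmonic. It is square integrable for a complete metric, so
$\db^*\beta_F=0$, and this says $\db\alpha=0$.

For $p\nmid2N$, the spherical Hecke algebras of the two groups have the
same image on the spherical vectors of the Weil representation
\cite[Chapter~5]{MVW}. Let $T$ be a self-adjoint Hecke operator at~$p$ with
$TF=cF$. Choose $T'$ on $\Mp_2$ with $T\Theta=T'\Theta$. Then
$T'\beta_F=c\beta_F$. The operator $T'$ is normal, so $T'^*\beta_F=c\beta_F$
as well, and hence $TF^\sharp=cF^\sharp$. By Theorem~\ref{residue},
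$F^\sharp$ is a holomorphic modular form. If it were not cuspidal, its
Satake parameters would be those of a noncuspidal isobaric representation
of $\GL(4)$, contrary to \cite{JS}.
\end{proof}

\section{Proof of Main Theorem}

\begin{thm}\label{main}{\rm(Weight two from weight one)}
Let $N\in\N$ and let $F\in S_2(K(N))$ be an eigenform of general type, new
or old. We have the following.
\begin{itemize}
\item[(1)] If \eqref{star} holds, then $F\in\QQ_N$, and $F$ has an
expression~\eqref{quad} that satisfies the support conditions of
Theorem~\ref{intro}.
\item[(2)] If \eqref{star} fails, then $F$ is orthogonal to $\QQ_N$.
\item[(3)] An expression of the shape~\eqref{quad} is holomorphic if and
only if its Fourier expansion is supported on positive semidefinite indices.
In particular, $\QQ_N$ has a basis with rational Fourier coefficients.
\end{itemize}
\end{thm}

\begin{proof}
Assume \eqref{star}. The global root number is~$1$, so
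$\prod_p\epsilon_p(F)=1$ and $F$ is symmetric. Let $E\subseteq S_2(K(N))$ be
the space of forms with the same Hecke and Atkin--Lehner eigenvalues as~$F$.
Take a nonzero $F_1\in E$. By Lemma~\ref{harmonic}, $F_1^\sharp$ is a
symmetric cusp form in~$\pi$. Let $F'$ be an eigenform in $\pi$ with other
Atkin--Lehner signs. Either $F'$ is antisymmetric, or $\beta_{F'}=0$ by
Proposition~\ref{nonzero}. In both cases $\<F_1^\sharp,F'\>=0$. Hence
$F_1^\sharp\in E$. By \eqref{adjoint} and Proposition~\ref{nonzero},
$$
\<F_1^\sharp,F_1\>=\|\beta_{F_1}\|^2>0 .
$$
So $F_1\mapsto F_1^\sharp$ is an injective linear map from the finite
dimensional space $E$ to itself. Thus $F=F_1^\sharp$ for some $F_1$, and
Theorem~\ref{residue} proves~(1).

In (3), necessity is the Koecher principle. Conversely, suppose that the
expansion is supported on positive semidefinite indices. It converges
absolutely at some imaginary part $Y_0$, and so it converges on all of
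$\{\IM\Omega>Y_0\}$. The form has no poles there. Every Humbert surface has
a representative $n\tau+rz+N\omega=0$ \cite{GH}. This representative is a
cone, so it meets $\{\IM\Omega>Y_0\}$. Hence the form has no poles at all.
Weak Jacobi forms have bases with rational coefficients, their lifts have
rational expansions, and the conditions just found are linear over~$\Q$.
This proves~(3). Item~(2) is proved in the next section.
\end{proof}

A newform satisfies the sign condition in \eqref{star} automatically, so
Theorem~\ref{intro} is a special case.

\begin{cor}
Let an abelian surface over $\Q$ have the $L$-function of a nonlift newform
$F\in S_2(K(N))$. The surface has analytic rank zero if and only if
$F\in\QQ_N$.
\end{cor}

\section{Proof of Orthogonality}

We prove item~(2) of Theorem~\ref{main}. The forms in $\QQ_N$ are symmetric,
so we may assume that $F$ is symmetric. By Proposition~\ref{nonzero} it
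suffices to prove the following statement. For holomorphic lifts it would
be an exchange of integrals, but our lifts of weight one need not be square
integrable.

\begin{prop}
Let $F\in S_2(K(N))$ be symmetric, with $\beta_F=0$ and
$\<\theta_2(\tau,\cdot),F\>=0$. Then $F$ is orthogonal to $\QQ_N$.
\end{prop}

We need one estimate. Call a function on $\Half_2$ {\it tame\/} if the
integral of its absolute value over the unit ball about $gZ_0$ is bounded
by a polynomial in the entries of $g\in G(\R)^+$. A tame function times a
cusp form is integrable over a fundamental domain made of Siegel sets.

\begin{lm}\label{tame}
The functions
$$
\sum_{\lambda\ne0}\frac{e^{-M(\lambda)}}{|s_\lambda|},\qquad
\sum_{\lambda\ne0,\ Q(\lambda)\le0}\frac{e^{-M(\lambda)}}{|s_\lambda|^2},\qquad
\sum_{\lambda\wedge\mu\ne0}\frac{e^{-M(\lambda)-M(\mu)}}{|s_\lambda s_\mu|},
$$
where $\lambda$ and $\mu$ run over $\Lambda'$, are tame.
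\end{lm}

\begin{proof}
Let $B$ be a unit ball. Measure lengths and angles by the majorant at its
center, which is comparable to $M$ throughout~$B$. For real unit vectors
$\lambda$ and $\mu$ at an angle $\gamma$, we claim that
$$
\int_B|s_\lambda|^{-1}\ll1,\qquad
\int_B|s_\lambda s_\mu|^{-1}\ll|\sin\gamma|^{-1}.
$$
By homogeneity we may fix $B$, and by compactness we may work locally. The
first bound holds because the zeros of $(\lambda,Z)$ are simple. For the
second write $\mu=\lambda\cos\gamma+\lambda^*\sin\gamma$ with
$\lambda,\lambda^*$ orthonormal. Near a common zero, $(\lambda,Z)$ and
$(\lambda^*,Z)$ are part of a holomorphic coordinate system, and the bound
follows by integrating first in the second coordinate. Away from the common
zeros we have $\max(|s_\lambda|,|s_\mu|)\gg|\sin\gamma|$, and the first
bound applies.

For nonzero lattice vectors, the lengths of $\lambda$ and
$\lambda\wedge\mu$ at $gZ_0$ are at least the reciprocal of a polynomial
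in~$g$. Summing the two bounds against the Gaussians proves the lemma for
the first and third functions. For the second, $Q(\lambda)\le0$ gives
$2|s_\lambda|^2\ge M(\lambda)$.
\end{proof}

\begin{proof}[Proof of the proposition]
Let $H=\Phi_2(g)+\sum_i\Phi_1(g_i)\Phi_1(g_i')$ be holomorphic. Let $H^R$ be
the same expression with each $\Phi_k$ replaced by $\Phi_k^R$. It is smooth
and has polynomial growth. Pulling $\beta_F=0$ back to $w=0$ gives
$\<\theta_1(\tau_1)\otimes\theta_1(\tau_2),F\>=0$. So $\<H^R,F\>=0$ by
Fubini's theorem, and it suffices to show that $\<H-H^R,F\>\to0$.

Write $\Phi_1=\Phi_1^1+T_1^1$ and expand
\begin{multline*}
H-H^R=T_2^R(g)\\
+\sum_i\bigl(T_1^R(g_i)\Phi_1(g_i')+\Phi_1(g_i)T_1^R(g_i')
-T_1^R(g_i)T_1^R(g_i')\bigr)
\end{multline*}
by \eqref{tail}. The coefficients $c(\lambda)$ vanish for large
$Q(\lambda)$ and are $O(e^{C\sqrt{|Q(\lambda)|}})$. So, uniformly in
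$R\ge1$, the $\lambda$-term of $T_k^R$ is
$O(e^{-M(\lambda)}|s_\lambda|^{-k})$.

Call a term {\it singular\/} if it is a term of $T_2^R$ with
$Q(\lambda)>0$, or a product indexed by two proportional vectors of
positive norm. The other terms are dominated by a tame function independent
of~$R$. This follows from Lemma~\ref{tame}, the polynomial growth of
$\Phi_1^1$, and the bound $2|s_\lambda|^2\ge M(\lambda)$ for
$Q(\lambda)\le0$. These terms tend to zero almost everywhere, so their
contribution to $\<H-H^R,F\>$ tends to zero.

Fix $R$ and a primitive $\lambda\in\Lambda'$ with $Q(\lambda)>0$. The
singular terms on the line through $\lambda$ add up to
$P(|s_\lambda|^2)\,\bar s_\lambda^{\,-2}$, where $P$ is smooth and decays
exponentially. Near a general point of $\lambda^\perp$, all the other terms
together are $O(|s_\lambda|^{-1})$ and $H-H^R$ is smooth. So $P(0)=0$. Only
finitely many $\Gamma$-orbits of $\lambda$ occur. The sum of all singular
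terms therefore converges absolutely with polynomial growth, and its
pairing with $F$ unfolds to finitely many integrals
$$
\int_{(\Gamma\cap G_\lambda)\backslash\Half_2}
P(|s_\lambda|^2)\,\bar s_\lambda^{\,-2}\,\bar F .
$$
Here $G_\lambda\cong\SO(2,2)^0$ is the connected stabilizer of~$\lambda$,
and $\Gamma\cap G_\lambda$ has finite covolume in it. Such an integral
vanishes if the average
$$
F_\lambda(Z)=\int_{(\Gamma\cap G_\lambda)\backslash G_\lambda}F(bZ)\,db
$$
vanishes. Now $(\lambda,Z)^2F_\lambda(Z)$ is a $G_\lambda$-invariant
holomorphic function on $\Half_2$. The complexification of $G_\lambda$ has
an open orbit on the quadric $(Z,Z)=0$, so this function is constant. It
vanishes on $\lambda^\perp$, so $F_\lambda=0$. Thus the singular terms
contribute nothing, and the proof of Theorem~\ref{main} is complete.
\end{proof}

\section{What remains in weight two?}

By Theorem~\ref{main}, the construction misses exactly the nonlift newforms
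of positive analytic rank. Their Hecke eigenvalues may still be reached by
twisting. Let $F$ be a nonlift newform with representation~$\pi$, and let
$\chi$ be a quadratic Dirichlet character. Then $\pi\otimes\chi$ is of
general type, is generic at every prime, and has the same real component
as~$\pi$. By \cite{RS} it contains a paramodular newform of weight two. If
$L(\frac12,\pi\otimes\chi)\ne0$, this newform has an
expression~\eqref{quad}, and it determines the eigenvalues of $F$ at almost
all primes. We do not prove that such a $\chi$ always exists.

The second question is effectivity. By items (1) and~(3) of
Theorem~\ref{main}, the newforms of analytic rank zero come from solutions
of an explicit system of rational linear equations in $O(N^2)$ unknowns.
Finitely many of the equations imply the rest, but we give no bound on how
many are needed.

\begin{thebibliography}{99}

\bibitem{AB} J. Adams, D. Barbasch, {\it Genuine representations of the
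metaplectic group}, Compositio Math. {\bf 113} (1998).

\bibitem{Bor} R. Borcherds, {\it Automorphic forms with singularities on
Grassmannians}, Invent. Math. {\bf 132} (1998).

\bibitem{BG} L. Borisov, P. Gunnells, {\it Toric modular forms and
nonvanishing of $L$-functions}, J. Reine Angew. Math. {\bf 539} (2001).

\bibitem{BCP} G. Bossard, C. Cosnier-Horeau, B. Pioline, {\it Exact
effective interactions and 1/4-BPS dyons in heterotic CHL orbifolds},
SciPost Phys. {\bf 7} (2019).

\bibitem{BCGP} G. Boxer, F. Calegari, T. Gee, V. Pilloni, {\it Modularity
theorems for abelian surfaces}, arXiv:2502.20645.

\bibitem{BK} A. Brumer, K. Kramer, {\it Paramodular abelian varieties of odd
conductor}, Trans. Amer. Math. Soc. {\bf 366} (2014).

\bibitem{BPPTVY} A. Brumer, A. Pacetti, C. Poor, G. Tornar\'ia, J. Voight,
D. Yuen, {\it On the paramodularity of typical abelian surfaces}, Algebra
Number Theory {\bf 13} (2019).

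\bibitem{Dem} J.-P. Demailly, {\it Estimations $L^2$ pour l'op\'erateur
$\db$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une
vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup.
{\bf 15} (1982).

\bibitem{EZ} M. Eichler, D. Zagier, {\it The Theory of Jacobi Forms},
Birkh\"auser, 1985.

\bibitem{GQT} W. T. Gan, Y. Qiu, S. Takeda, {\it The regularized
Siegel--Weil formula (the second term identity) and the Rallis inner
product formula}, Invent. Math. {\bf 198} (2014).

\bibitem{GS} W. T. Gan, G. Savin, {\it Representations of metaplectic groups
I: epsilon dichotomy and local Langlands correspondence}, Compositio Math.
{\bf 148} (2012).

\bibitem{Gr} V. Gritsenko, {\it Arithmetical lifting and its applications},
Number Theory (Paris, 1992--1993), London Math. Soc. Lecture Note Ser.
{\bf 215}, 1995.

\bibitem{GH} V. Gritsenko, K. Hulek, {\it Minimal Siegel modular
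threefolds}, Math. Proc. Cambridge Philos. Soc. {\bf 123} (1998).

\bibitem{GN} V. Gritsenko, V. Nikulin, {\it Automorphic forms and Lorentzian
Kac--Moody algebras II}, Internat. J. Math. {\bf 9} (1998).

\bibitem{GPY} V. Gritsenko, C. Poor, D. Yuen, {\it Borcherds products
everywhere}, J. Number Theory {\bf 148} (2015).

\bibitem{GPY2} V. Gritsenko, C. Poor, D. Yuen, {\it Antisymmetric
paramodular forms of weights 2 and 3}, Int. Math. Res. Not. (2020).

\bibitem{Howe} R. Howe, {\it Transcending classical invariant theory},
J. Amer. Math. Soc. {\bf 2} (1989).

\bibitem{JS} H. Jacquet, J. Shalika, {\it On Euler products and the
classification of automorphic representations I, II}, Amer. J. Math.
{\bf 103} (1981).

\bibitem{KV} M. Kashiwara, M. Vergne, {\it On the Segal--Shale--Weil
representations and harmonic polynomials}, Invent. Math. {\bf 44} (1978).

\bibitem{Kn} M. Kneser, {\it Witts Satz f\"ur quadratische Formen \"uber
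lokalen Ringen}, Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. II (1972).

\bibitem{KM} S. Kudla, J. Millson, {\it The theta correspondence and
harmonic forms I}, Math. Ann. {\bf 274} (1986).

\bibitem{Li} J.-S. Li, {\it Nonexistence of singular cusp forms},
Compositio Math. {\bf 83} (1992).

\bibitem{LMFDB} The LMFDB Collaboration, {\it The $L$-functions and modular
forms database}, genus 2 curves over $\Q$.

\bibitem{LPSZ} D. Loeffler, V. Pilloni, C. Skinner, S. Zerbes, {\it Higher
Hida theory and $p$-adic $L$-functions for $\operatorname{GSp}_4$}, Duke
Math. J. {\bf 170} (2021).

\bibitem{MVW} C. M{\oe}glin, M.-F. Vign\'eras, J.-L. Waldspurger,
{\it Correspondances de Howe sur un corps $p$-adique}, Lecture Notes in
Math. {\bf 1291}, Springer, 1987.

\bibitem{OO} K. Okamoto, H. Ozeki, {\it On square-integrable
$\db$-cohomology spaces attached to hermitian symmetric spaces}, Osaka J.
Math. {\bf 4} (1967).

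\bibitem{PY} C. Poor, D. Yuen, {\it Paramodular cusp forms}, Math. Comp.
{\bf 84} (2015).

\bibitem{Prz} T. Przebinda, {\it The duality correspondence of infinitesimal
characters}, Colloq. Math. {\bf 70} (1996).

\bibitem{Ral} S. Rallis, {\it On the Howe duality conjecture}, Compositio
Math. {\bf 51} (1984).

\bibitem{Raum} M. Raum, {\it Efficiently generated spaces of classical
Siegel modular forms and the B\"ocherer conjecture}, arXiv:1002.3883.

\bibitem{RS} B. Roberts, R. Schmidt, {\it Local Newforms for
$\operatorname{GSp}(4)$}, Lecture Notes in Math. {\bf 1918}, Springer, 2007.

\bibitem{Sch1} R. Schmidt, {\it Packet structure and paramodular forms},
Trans. Amer. Math. Soc. {\bf 370} (2018).

\bibitem{Sch2} R. Schmidt, {\it Paramodular forms in CAP representations of
$\operatorname{GSp}(4)$}, Acta Arith. {\bf 194} (2020).

\bibitem{WR} M. Westerholt-Raum, {\it Harmonic weak Siegel Maa{\ss} forms
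I}, arXiv:1510.03342.

\bibitem{Yam} S. Yamana, {\it $L$-functions and theta correspondence for
classical groups}, Invent. Math. {\bf 196} (2014).

\end{thebibliography}

\end{document}
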